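# Serrin's and Alexandrov's theorems for every radial log-convex density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the symmetry theorems of Serrin, Gidas–Ni–Nirenberg and Alexandrov for every smooth radial log-convex density. They hold in Euclidean space, hyperbolic space and the hemisphere, and more generally on rotationally symmetric manifolds with strictly convex centred balls and nonincreasing radial curvature. This answers a question of Accornero and Ciraolo and proves a conjecture of Johne and Silini. It also gives a new proof of Chambers' log-convex density theorem and extends it to these manifolds. The tool is a moving plane method that does not require the reflections to be symmetries.

## 1. Results

Let $n\ge2$ and $0<R_0\le\infty$. Equip $M=\{x\in\mathbb R^n:|x|<R_0\}$ with a smooth metric and a smooth density of the form
$$g=dr^2+h(r)^2g_{S^{n-1}},\qquad e^{\psi(r)},\qquad r=|x|.$$
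Write $o$ for the origin and $\Delta_\psi=\Delta+\langle\nabla\psi,\nabla\cdot\rangle$. Tangent vectors are measured with $g$. The radial and tangential sectional curvatures are $K=-h''/h$ and $\bar K=(1-h'^2)/h^2$. We assume
$$h'>0,\qquad K'\le0,\qquad \psi''\ge0. \tag{H}$$
Admissible metrics include $\mathbb R^n$, $\mathbb H^n$, the open hemisphere $S^n_+$, paraboloids of revolution, the cigar $h=\tanh r$, and $h=re^{r^2}$.

Differentiation shows that
$$h^2(\bar K-K)=-\int_0^rh^2K'\ge0. \tag{1}$$
Let $M_0$ be the closed set where $\psi'=K'=0$ and, if $n\ge3$, also $\bar K=K$. The curvature and the density are constant on connected subsets of $M_0$. Small off-centre balls inside $M_0$ solve the overdetermined and curvature problems below, so this set must appear as an exception. It has empty interior if $\psi$ is strictly increasing or $K$ is strictly decreasing.

**Theorem A.** *Assume (H). Let $\Omega\Subset M$ be a connected open set with $C^2$ boundary, let $f$ be locally Lipschitz, and let $u\in C^2(\bar\Omega)$ satisfy*
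$$\Delta_\psi u+f(u)=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad\nabla u\ne0\ \text{ on }\partial\Omega .$$
*Suppose that either* (i) *$|\nabla u|$ is constant on $\partial\Omega$, or* (ii) *$\Omega$ is a centred ball. Then, unless $\Omega\subset M_0$, the domain $\Omega$ is a centred ball and $u$ is radial.*

Next let $F$ be a smooth function on an open convex set of symmetric $(n-1)\times(n-1)$ matrices. Assume that $F$ and its domain are invariant under orthogonal conjugation, and that $F'$ is positive definite. Examples are the trace and $\sigma_k$ on the Gårding cone.

**Theorem B.** *Assume (H). Let $\Sigma\subset M$ be a smooth, closed, connected, embedded hypersurface with outer normal $\nu$. Suppose its second fundamental form $\mathcal A=\nabla\nu$ takes values in the domain of $F$, and*
$$F(\mathcal A)+\partial_\nu\psi=\text{const}.$$
*Then $\Sigma$ is a centred sphere or $\Sigma\subset M_0$. In particular this holds when the weighted mean curvature $H+\partial_\nu\psi$ is constant.*

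Suppose $n\ge3$ or $K$ is constant. By (1), $M_0$ is then a centred ball of a space form, possibly $\{o\}$ or all of $M$. The classical theorems [Al, Se, GNN, KP] apply there, so the exceptional solutions are geodesic balls and spheres too. In particular:

**Corollary.** *Give $\mathbb R^n$, $\mathbb H^n$ or $S^n_+$ any smooth radial log-convex density. Every domain as in Theorem A(i) is a geodesic ball. Every closed connected embedded hypersurface of constant weighted mean curvature bounds a geodesic ball. In both cases the ball is centred at $o$ unless the density is constant on it.*

**Theorem C.** *Assume (H). Centred balls minimize weighted perimeter among relatively compact sets of the same weighted volume. If $M_0$ has empty interior, they are the only minimizers up to null sets.*

Log-convexity cannot be weakened to convexity and monotonicity of the density.

**Proposition D.** *There are exponents $\alpha$ arbitrarily close to $n+1$, and convex domains $0\in\Omega\subset\mathbb R^n$ that are not balls, on which $\operatorname{div}(|x|^\alpha\nabla u)=-|x|^\alpha$ has a bounded weak solution with $u=0$ and $|\nabla u|$ constant on $\partial\Omega$.*

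### Previous results

*Serrin's problem.* The moving plane method gives Theorem A in unweighted space forms [Se, GNN, KP]. The results for weights or variable curvature in [FR, AC, AFS] use integral identities. They treat affine $f$, and assume a lower Ricci or Bakry–Émery bound or a condition on the unknown solution. For a log-convex density on $\mathbb R^n$, the Bakry–Émery tensor $-\nabla^2\psi$ has the wrong sign.

Accornero and Ciraolo [AC, Example 2] ask whether Serrin's theorem holds for these densities when $f\equiv1$. Theorem A answers this for every $f$. They also leave open rigidity for the weights $|x|^\alpha$, apart from an annular example at $\alpha=1-n$. Proposition D disproves it for some positive exponents; we do not decide it for every $\alpha$.

*Alexandrov's problem.* Brendle [B1] treated constant mean curvature in a large class of unweighted warped products. Johne–Silini [JS] and Bai–Xia [BX] extended his method to nondecreasing radial densities satisfying a third-order differential inequality. In $\mathbb R^n$ it reads
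$$\big(\psi''+\tfrac12\psi'^2+n\psi'/r\big)'\ge0.$$
This implies convexity, but fails for example for $\psi=\sqrt{1+r^2}$. The case of all radial log-convex densities on $\mathbb R^n$ and $\mathbb H^n$ is stated as a conjecture in [JS]. Theorem B proves it and allows general elliptic curvature functions. The papers [B1, BX] also cover some warped products outside (H).

*Isoperimetry.* In $\mathbb R^n$, Theorem C is Brakke's conjecture [RCBM], proved by Chambers [Ch]. There the convexity of $\psi$ is also necessary [RCBM]. Silini [Si] treated $\mathbb H^n$, and unweighted surfaces are treated in [MHuH]. These results concern minimizers, whereas Theorem B concerns all embedded critical points.

### The idea

Take $\Sigma\subset\mathbb R^n$ with $H+\partial_\nu\psi$ constant. Move in *all* hyperplanes at distance $t$ from $o$ simultaneously. Suppose the first contact occurs at some $t>0$, between $x\in\Sigma$ and its mirror image $y\in\Sigma$, where $|x|>|y|$. As usual, $H(x)\ge H(y)$.

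The contact is also extremal with respect to the direction of the hyperplane. This forces both normal lines through the point $p$ of the hyperplane nearest to $o$. Thus $x=p+\ell\xi$ and $y=p+\ell\xi^*$, where the normals $\xi,\xi^*$ are mirror images. Since
$$|p+s\xi^*|=|p+(s-2\langle p,\xi\rangle)\xi|,$$
strict convexity of $\psi$ along the line $p+\mathbb R\xi$ would give $\partial_\nu\psi(x)>\partial_\nu\psi(y)$, a contradiction.

In variable curvature we replace reflections by pairs of reflected geodesics, and we order them using an auxiliary Lorentzian metric. The method draws on moving planes, on two-point maximum principles (see [B2]), and on mirror couplings of Brownian motion [Ke, PG].

## 2. Mirror pairs

Put $V(r)=\int_0^rh$. Then
$$\nabla V=h\,\partial_r,\qquad\nabla^2V=h'g>0,\qquad \nabla^2\psi=\psi''dr^2+\psi'\frac{h'}h(g-dr^2)\ge0. \tag{2}$$
In particular, geodesics contained in a fixed compact set have bounded length.

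A *plane* is the intersection of $M$ with a two-dimensional linear subspace. It is totally geodesic, with metric $dr^2+h^2d\varphi^2$.

For $p\ne o$ and $\xi\in T_pM$, write $\xi_r=\langle\xi,\partial_r\rangle$ and $\xi^*=\xi-2\xi_r\partial_r$. A **mirror pair** with base $p$ consists of two geodesics
$$\gamma_1(s)=\exp_p(s\xi),\qquad\gamma_2(s)=\exp_p(s\xi^*),\qquad0\le s\le\ell,$$
where $|\xi|=1$, $\xi_r>0$ and $\ell>0$, together with a plane $\Pi$ containing them. It *ends* at $(x,y)=(\gamma_1(\ell),\gamma_2(\ell))$. Both geodesics have the same Clairaut constant $L=h^2\dot\varphi$, and we orient $\Pi$ so that $L\ge0$. A subscript $i$ on a radial function denotes its value along $\gamma_i$.

Extended backwards, $\gamma_1$ is closest to $o$ at some time $-\sigma<0$, and $r_1$ is a strictly increasing function of $|s+\sigma|$. The geodesic $\gamma_2$ is $O(n)$-congruent to $\gamma_1(\cdot-2\sigma)$. Hence $r_2(s)<r_1(s)$ for $s>0$.

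We use the following notation.

- $\nu_i=\dot\gamma_i(\ell)$.
- $T:T_xM\to T_yM$ is parallel transport back along $\gamma_1$, followed by $*$, followed by parallel transport along $\gamma_2$. It is an isometry with $T\nu_1=\nu_2$. We put $\hat v=(v,Tv)$.
- $E_1$ is $\dot\gamma_1$ rotated by $\pi/2$ in $\Pi$, and $E_2$ is $\dot\gamma_2$ rotated by $-\pi/2$. Thus $TE_1=E_2$.
- $J_i=\langle\nabla V,\dot\gamma_i\rangle$ and $j=J_1+J_2$. By (2), $\dot J_i=h_i'$. Thus $j(0)=0$ and $j>0$ for $s>0$.
- $X_i=(h_i/r_i)\gamma_i$, regarded as a curve in $\mathbb R^2$, and $D=\det(X_1,X_2)$.

The geodesic equations $\dot r^2=1-L^2/h^2$ and $\ddot r=h'L^2/h^3$ give
$$\ddot X_i=-k_iX_i,\qquad k=K+(\bar K-K)L^2/h^2. \tag{3}$$

Call the pair **short** if $D\ge0$ on $[0,\ell]$. If $L=0$, then $D\equiv0$. If $L>0$, then $D=h_1h_2\sin\delta$, where $\delta=\varphi(\gamma_2)-\varphi(\gamma_1)$ increases strictly from $0$. In that case short means $\delta(\ell)\le\pi$.

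Define
$$q_0=\langle\nabla\psi,\nu_1\rangle-\langle\nabla\psi,\nu_2\rangle,$$
$$q_1=\frac1{j(\ell)^2}\int_0^\ell(K_2-K_1)j^2\,ds,\qquad q_2=\frac1{h(|x|)^2}\int_0^\ell(k_2-k_1)D\,ds.$$
For $v=v_0\nu_1+v_1E_1+v^\perp\in T_xM$ with $v^\perp\perp\Pi$, put
$$Q(v)=q_1v_1^2+q_2|v^\perp|^2.$$
These objects depend continuously on the mirror pair.

**Lemma 1.** *For a short pair, $q_0,q_1,q_2\ge0$. If $L>0$ and $q_0=q_1=(n-2)q_2=0$, then $x,y\in M_0$.*

*Proof.* We have $q_0=\int_{\ell-2\sigma}^\ell\nabla^2\psi(\dot\gamma_1,\dot\gamma_1)\,ds\ge0$. Where $h\ge L$, identity (1) gives
$$k'=\Big(1-\frac{L^2}{h^2}\Big)K'-\frac{4L^2h'}{h^3}(\bar K-K)\le0.$$
Since $r_2\le r_1$, it follows that $q_1,q_2\ge0$.

Let $L>0$. If $q_0=0$, then (2) gives $\psi'(|x|)=0$, because $\nu_1$ is not radial. Hence $\psi'=0$ on $[0,|x|]$. If $q_1=0$, then $K$ is constant on $[|y|,|x|]$. If $q_2=0$, then $k$ is constant on that interval, so $\bar K=K$ there. ∎

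Near the diagonal, $T$ is almost a reflection. Put
$$\tau(x,y)=V(x)-V(y),$$
and let $e\in T_xM$ be the parallel transport of $\partial_r|_p$ along $\gamma_1$.

**Lemma 2.** (a) *Fix $0<t_0<R<R_0$. Uniformly over mirror pairs with $|p|\ge t_0$ and $|x|\le R$, we have, in Cartesian coordinates,*
$$x-y=\frac{\tau\,e}{h(|p|)}+O(\tau^2),\qquad Tv=v-2\langle v,e\rangle e+O(\tau|v|),\qquad\langle\nabla V,e\rangle=h(|p|)+O(\tau).$$

(b) *Let $|x|>t>0$, and let $e_0\in T_xM$ be a unit vector with $\langle\nabla V,e_0\rangle\ge h(t)$. Then there are mirror pairs with $|p_m|\ge t$, ending at $(x,y_m)$, such that $y_m\to x$ and $e_m\to e_0$.*

*Proof.* (a) Put $\zeta=\ell\xi$. The difference $J_1(s)-J_2(s)=\int_{s-2\sigma}^sh_1'$ is comparable to $\sigma$. It is therefore comparable to its initial value $2h(|p|)\xi_r$. Integrating gives $\tau\ge c\,\zeta_r$.

The set of $(p,\zeta)$ with $|p|\ge t_0$, $\zeta_r\ge0$ and $|\exp_p\zeta|\le R$ is compact, and $x,y,T,e$ are smooth functions of $(p,\zeta)$ near it. When $\zeta_r=0$, we have $x=y$, the map $T$ is the reflection in $e^\perp$, and $\langle\nabla V,e\rangle=h(|p|)$ by (2). This proves the last two estimates.

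When $\zeta_r=0$, the Gauss lemma in $\Pi$ also shows that $d(\exp_p)_\zeta\partial_r$ is a multiple of $e$. Hence $x-y=\beta\zeta_re+O(\zeta_r^2)$ with $\beta$ bounded. Applying $dV$ gives $\tau=\beta\zeta_rh(|p|)+O(\zeta_r^2)$, and the first estimate follows.

(b) If $e_0=\partial_r$, use radial pairs with bases tending to $x$. Otherwise, work in the plane tangent to $\partial_r$ and $e_0$. Take the geodesic that arrives at $x$ orthogonally to $e_0$ with $\dot r>0$.

Transport $e_0$ in parallel along it. By (2), $\langle\nabla V,e_0\rangle$ is constant. So at the point $p$ of the geodesic closest to $o$, we have $e_0=\partial_r$ and $|p|\ge t$. Choose bases $p_m\to p$ on the geodesic between $p$ and $x$. ∎

## 3. The two-point maximum principle

Fix a plane $\Pi$. On $N=\{(a,y)\in(0,R_0)\times\Pi:|y|<a\}$ consider the Lorentzian metric
$$\mathfrak g=-da^2+dr^2+h(r)^2d\varphi^2+\frac{(h(r)^2d\varphi)^2}{h(a)^2-h(r)^2},$$
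where $(r,\varphi)$ are the polar coordinates of $y$. It is smooth also at $y=o$. A curve parametrized by $a$ is causal when
$$\varphi'^2\le(1-r'^2)\big(h(r)^{-2}-h(a)^{-2}\big). \tag{4}$$

For $x,y\in\Pi$ with $|x|>|y|$, let $\pi(x,y)=(|x|,\tilde y)\in N$, where $\tilde y$ is $y$ rotated by $-\varphi(x)$. For a curve $c(s)=\pi(x(s),y(s))$, direct expansion gives
$$\mathfrak g(\dot c,\dot c)=|\dot y|^2-|\dot x|^2+\frac{(L_x-L_y)^2}{h(|x|)^2-h(|y|)^2}, \tag{5}$$
where $L_x=\langle\partial_\varphi,\dot x\rangle$ and $L_y=\langle\partial_\varphi,\dot y\rangle$.

Thus $\pi$ is a semi-Riemannian submersion for the metric $(-g)\oplus g$, with horizontal vectors given by $L_x=L_y$. Horizontal lifts of geodesics are geodesics [ON, Ch. 7]. So each null geodesic of $N$ lifts to a pair of geodesics of $\Pi$ with equal speeds and equal Clairaut constants.

We use three standard facts about locally Lipschitz causal curves [Mi, §2]:

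- Uniform limits of causal curves are causal.
- If a causal curve is not a reparametrized null geodesic, its endpoints can be joined by a timelike curve.
- Being joined by a timelike curve is an open relation.

For $t>0$, a **$t$-path** is a continuous curve $a\mapsto(a,y(a))$, $t\le a\le a_1$, that starts at $r=t$, $\varphi=0$ and is a causal curve in $N$ for $a>t$.

Given $x,y\in M$ with $|x|>|y|$, move both into $\Pi$ by an element of $O(n)$ and set
$$Z(x,y)=\sup\{t:\text{some $t$-path ends at }\pi(x,y)\},\qquad\mathcal O_t=\{Z\ge t\}\quad(t>0).$$
Here and below $\sup\emptyset=0$. Since $\varphi\mapsto-\varphi$ is an isometry of $N$, the function $Z$ is well defined and $O(n)$-invariant. In $\mathbb R^n$, the next lemma identifies $Z$ with the distance from $o$ to the bisector of $x$ and $y$.

**Lemma 3.**

(a) *A mirror pair with base $p$ ends in $\mathcal O_{|p|}$.*

(b) *$Z$ is upper semicontinuous on $\{|x|>|y|\}$.*

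(c) *If $Z(x,y)=t>0$, some short mirror pair with $|p|=t$ ends at $(x,y)$.*

(d) *Every point of $\mathcal O_t$ is a limit of points with $Z>t$. Every pair $x\ne y$ with $|x|=|y|$ is a limit of points with $Z>0$.*

*Proof.* (a) By (5), the pair projects to a null curve.

(b) Consider $t_m$-paths with $t_m\to t>0$ and endpoints converging in $N$. The curves $y_m(a)$ are $1$-Lipschitz for $g$, so a subsequence converges uniformly to a curve $y(a)$.

The function $a-|y(a)|$ is nondecreasing and positive at the end. It therefore vanishes exactly on an interval $[t,t']$. On that interval (4) forces $\varphi=0$, and after $t'$ the limit is causal. So the limit contains a $t'$-path with $t'\ge t$. This proves (b). It also shows that the supremum defining $Z$ is attained when it is positive.

(c) Take any $t$-path ending at $z=\pi(x,y)$. We claim it is a null geodesic for $a>t$. If not, some point $z'$ of the path, as near the start as we like, is joined to $z$ by a timelike curve.

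Fix $\theta\in(0,1)$ and replace the initial piece up to $z'$ by its image under
$$(a,r,\varphi)\mapsto(a+\varepsilon,r+\varepsilon,\theta\varphi).$$
We have $h(r)^{-2}-h(a)^{-2}=\int_r^a2h'/h^3$, and the integrand is positive and continuous. So the new piece satisfies (4) for small $\varepsilon>0$. If $\theta$ is near $1$ and $\varepsilon$ is small, its endpoint is still joined to $z$ by a timelike curve. This gives a $(t+\varepsilon)$-path to $z$, a contradiction.

The path therefore lifts to two unit speed geodesics with equal Clairaut constants. They have finite length and issue from a common point $p$ with $|p|=t$. Their initial velocities have equal tangential parts, and $r_2<r_1$ afterwards. So they form a mirror pair.

Suppose $L>0$ and $\delta(s_0)=\pi$ for some $s_0<\ell$. Reflecting the part before $s_0$ by $\varphi\mapsto-\varphi$ gives a $t$-path to $z$ with a corner. This contradicts the claim, so the pair is short.

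(d) For the first statement, move the base of the pair in (c) slightly outward. For the second, take $p=\varepsilon(x-y)$ and $\ell\xi=x$ in Cartesian coordinates, and let $\varepsilon\downarrow0$. ∎

**Proposition 4.** *Let a short mirror pair with $|p|\ge t$ end at $(x,y)$, and put $\mathbf n=(\nu_1,-\nu_2)$.*

(a) *For every $v\in T_xM$ there is a smooth curve in $\mathcal O_t$ through $(x,y)$ with velocity $(v,v')$, where $|v'|=|v|$.*

(b) *If a $C^2$ function $\Phi$ has a local minimum on $\mathcal O_t$ at $(x,y)$, then for some $\lambda\ge0$,*
$$\nabla\Phi=\lambda\mathbf n,\qquad\nabla^2\Phi(\hat v,\hat v)\ge\lambda Q(v)\quad\text{for all }v\in T_xM.$$

*Proof.* We construct curves in $\mathcal O_t$ by deforming the pair while keeping (5) nonpositive. Small deformations keep $|x(s)|$ increasing, because $\dot r_1>0$ on $[0,\ell]$.

*Step 1: first-order deformations.* Let $Y\in T_x\Pi\oplus T_y\Pi$ satisfy $\langle Y,\mathbf n\rangle>0$. Extend $Y$ by parallel transport, and deform the pair on $[\ell/2,\ell]$ with variation field $(2s/\ell-1)Y$. There (5) equals
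$$-\frac{4\varepsilon}\ell\langle Y,\mathbf n\rangle+O(\varepsilon^2).$$
So $Y$ is the initial velocity of a smooth one-sided curve in $\mathcal O_t$. In (b), it follows that the component of $\nabla\Phi$ tangent to $\Pi\times\Pi$ is $\lambda\mathbf n$ with $\lambda\ge0$.

*Step 2: second-order deformations in $\Pi$.* We claim that for $v\in T_x\Pi$ and $\beta>0$ there is a curve in $\mathcal O_t$ through $(x,y)$ with velocity $\hat v$ whose covariant acceleration $\mathbf a$ satisfies
$$\langle\mathbf a,\mathbf n\rangle\le-Q(v)+\beta. \tag{6}$$

Extend the pair slightly beyond $\ell$. For $\kappa>0$, define $b$ by $b(0)=0$ and $\dot b=\kappa-(K_2-K_1)j^2$. Set
$$x_\varepsilon(s)=\exp_{\gamma_1(s)}\Big(\varepsilon jE_1+\frac{\varepsilon^2b}{2\dot r_1}\partial_r\Big),\qquad y_\varepsilon(s)=\exp_{\gamma_2(s)}(\varepsilon jE_2).$$
The second variation formula gives
$$|\dot x_\varepsilon|^2=1+\varepsilon^2(\dot j^2-K_1j^2+\dot b)+O(\varepsilon^3),\qquad|\dot y_\varepsilon|^2=1+\varepsilon^2(\dot j^2-K_2j^2)+O(\varepsilon^3).$$
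The field $\partial_\varphi$ is $\nabla V$ rotated by $\pi/2$. By (2) and the choice $j=J_1+J_2$,
$$\partial_\varepsilon(L_x-L_y)\big|_{\varepsilon=0}=(\dot jJ_1-jh_1')+(\dot jJ_2-jh_2')=0.$$
Moreover $L_x=L_y$ at $s=0$ for every $\varepsilon$, since the initial velocities have equal tangential parts. Hence $L_x-L_y=O(\varepsilon^2s)$.

The denominator in (5) is at least $cs$. Therefore (5) equals $-\kappa\varepsilon^2+O(\varepsilon^3)$, and $(x_\varepsilon(s),y_\varepsilon(s))\in\mathcal O_t$ for $s>0$ and small $|\varepsilon|$.

Now put $\varepsilon=\vartheta v_1/j(\ell)$ and $s=\ell+\vartheta v_0$. The resulting curve in $\vartheta$ has velocity $\hat v$. The mixed derivatives $\dot jE_i$ are orthogonal to $\nu_i$, so
$$\langle\mathbf a,\mathbf n\rangle=v_1^2\,\frac{b(\ell)}{j(\ell)^2}=v_1^2\Big(-q_1+\frac{\kappa\ell}{j(\ell)^2}\Big).$$
Small $\kappa$ gives (6).

*Step 3: rotations.* Suppose $x,y$ are linearly independent. We show that (6) holds for all $v\in T_xM$.

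Let $E$ be a Euclidean unit vector orthogonal to $\Pi$, with $v^\perp$ a nonnegative multiple of it. Along $\Pi$, the field $(r/h)E$ is a parallel unit normal. Choose $m\in\mathbb R^2$ with $m\cdot X_1(\ell)=m\cdot X_2(\ell)=1$.

The rotation field $A(z)=(m\cdot z)E-(E\cdot z)m$ equals $(m\cdot X_i)(r/h)E$ along $\gamma_i$. Thus $|A(x)|=1$ and $A(y)=TA(x)$. Since $A$ is Killing, $\langle\nabla_AA,\nu_i\rangle=-m\cdot\dot X_i(\ell)$.

By (3),
$$\frac d{ds}\det(X_1-X_2,\dot X_1-\dot X_2)=(k_2-k_1)D.$$
Also $m\cdot z=\det(X_1-X_2,z)/D$ at $s=\ell$, as one checks for $z=X_1,X_2$. So the acceleration of the $A$-orbit of $(x,y)$, paired with $\mathbf n$, equals
$$-m\cdot(\dot X_1-\dot X_2)(\ell)=-\frac1{D(\ell)}\int_0^\ell(k_2-k_1)D\,ds\le-q_2.$$

Compose the curve of Step 2 for $v-v^\perp$ with the flow of $|v^\perp|A$. The result stays in $\mathcal O_t$ and has velocity $\hat v$. Its mixed acceleration terms are normal to $\Pi$, so (6) holds.

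*Step 4: conclusion.* Once $\nabla\Phi=\lambda\mathbf n$ is known, a curve as in (6) gives $0\le\nabla^2\Phi(\hat v,\hat v)+\lambda\langle\mathbf a,\mathbf n\rangle$. Letting $\beta\to0$ yields the Hessian inequality. There are three cases.

- *The points $x,y$ are linearly independent.* Every vector normal to $\Pi\times\Pi$ is tangent to the $O(n)$-orbit of $(x,y)$. So $\nabla\Phi$ has no normal component, and Steps 1 and 3 give (a) and (b).

- *$L=0$.* The pair lies on a line through $o$, and $q_2=0$. Apply Steps 1 and 2 in every plane containing this line.

- *$L>0$ and $\delta(\ell)=\pi$.* Every plane $\Pi'$ containing the line through $x,o,y$ contains two congruent copies of the pair ending at $(x,y)$. Step 2 gives (a). The two copies have nonparallel vectors $\mathbf n$, so Step 1 gives $\nabla\Phi=0$. Any $Y\in T_xM\oplus T_yM$ is the sum of a vector tangent to the orbit and a vector tangent to some $\Pi'\times\Pi'$. By Step 1, either $Y$ or $-Y$ is a limit of initial velocities of smooth one-sided curves in $\mathcal O_t$. Hence $\nabla^2\Phi\ge0$, which is (b) with $\lambda=0$. ∎

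The next lemma will spread contact over the whole domain.

**Lemma 5.** *Let $S$ be a connected Riemannian manifold, and let $\mathcal Z$ be a nonempty relatively closed subset of $\{(x,y)\in S\times S:x\ne y\}$. Assume:*

1. *On $\mathcal Z$, if one coordinate stays in a compact set, so does the other.*
2. *If a smooth function $\chi$ has a local extremum on $\mathcal Z$, then $|\nabla_x\chi|=|\nabla_y\chi|$ there.*

*Then the points that occur as a coordinate of an element of $\mathcal Z$ are dense in $S$.*

*Proof.* It suffices to show that the closure $S'$ of this set is open. Let $a\in S'$. By assumption 1, for small $\varepsilon$ there is $(x_0,y_0)\in\mathcal Z$ with a coordinate in $B_\varepsilon(a)$, such that the injectivity radius exceeds $3\varepsilon$ at $x_0$, at $y_0$ and on $B_\varepsilon(a)$.

Since geodesics do not branch, the points $q\in B_\varepsilon(a)$ not equidistant from $x_0$ and $y_0$ are dense in that ball. Take one, say with $d(x_0,q)<d(y_0,q)$. Put
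$$\chi(x,y)=d(x,q)+\theta\sqrt{d(y,y_0)^2+\kappa^2},$$
choosing $\theta<1$ and $\kappa>0$ so that $\chi(x_0,y_0)<\theta\min\{d(y_0,q),2\varepsilon\}$.

The set $\{\chi\le\chi(x_0,y_0)\}$ is compact, and it misses the diagonal by the triangle inequality. So $\chi$ attains its minimum on $\mathcal Z$. If $x\ne q$ at the minimum, then $|\nabla_x\chi|=1>\theta\ge|\nabla_y\chi|$, contrary to assumption 2. Thus $q\in S'$. ∎

## 4. Proof of Theorem A

Extend $u$ to a $C^2$ function on $M$ that is negative outside $\bar\Omega$. Put
$$w(x,y)=u(y)-u(x),\qquad t=\sup\{Z(x,y):x\in\Omega,\ w(x,y)<0\}.$$

It suffices to prove that $\Omega\subset M_0$, or that $\Omega$ and $u|_\Omega$ are rotationally invariant. Indeed, an annulus $\{a<r<b\}$ cannot satisfy (i), because multiplying the radial equation by $u'$ gives
$$u'(b)^2-u'(a)^2=-2\int_a^b\Big((n-1)\frac{h'}h+\psi'\Big)u'^2\,dr<0.$$

If $t=0$, Lemma 3(d) gives $u(y)\ge u(x)$ whenever $x\in\Omega$ and $|y|=|x|$. This is rotational invariance.

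Assume $t>0$, and put
$$\mathcal K=\mathcal O_t\cap\{x\in\bar\Omega\},\qquad\mathcal Z=\{(x,y)\in\mathcal K:x\in\Omega,\ w=0\}.$$
By Lemma 3(d), $w\ge0$ at points of $\mathcal K$ with $x\in\Omega$. By Proposition 4(a) and continuity, $w\ge0$ on all of $\mathcal K$. By Lemmas 2 and 3, the compact closure $\bar{\mathcal K}$ adds only diagonal points to $\mathcal K$.

At each point of $\mathcal K$ choose a pair as in Lemma 3(c). With an orthonormal basis $b_i$ of $T_xM$, define
$$\hat\nabla\Phi=\nabla_x\Phi+T^{-1}\nabla_y\Phi,$$
$$\mathcal L\Phi=\sum_i\nabla^2\Phi(\hat b_i,\hat b_i)+\langle\nabla\psi(x),\nabla_x\Phi\rangle+\langle\nabla\psi(y),\nabla_y\Phi\rangle.$$
At a local minimum of $\Phi$ on $\mathcal O_t$, Proposition 4 and Lemma 1 give
$$\hat\nabla\Phi=0,\qquad\mathcal L\Phi\ge\lambda\big(q_0+q_1+(n-2)q_2\big)\ge0. \tag{7}$$
Also $\mathcal Lw=f(u(x))-f(u(y))\le Cw$. So if $\varepsilon>0$ and $w-\varepsilon\phi$ has a nonpositive local minimum on $\mathcal K$ with $x\in\Omega$, then at that point
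$$\hat\nabla w=\varepsilon\hat\nabla\phi,\qquad\mathcal L\phi\le C\phi. \tag{8}$$

### Case 1: $\mathcal Z\ne\emptyset$

At a point of $\mathcal Z$, take $\Phi=w$. Then $\nabla u(x)=-\lambda\nu_1$, $\nabla u(y)=-\lambda\nu_2$ and $\mathcal Lw=0$. If $\lambda L=0$, then $\nabla u$ is radial at both points. Otherwise (7) and Lemma 1 give $x,y\in M_0$.

We apply Lemma 5 with $S=\Omega$. Its first assumption holds because $u(x)=u(y)$ on $\mathcal Z$.

Suppose the second fails for $\chi$ at $z_0$. We may assume that $\chi$ has a strict local maximum $0$ on $\mathcal Z$ at $z_0$. On a small closed ball around $z_0$ we have $|\hat\nabla\chi|\ge c>0$, since $T$ is an isometry. For large $B$, the function $\phi=e^{B\chi}-1$ satisfies
$$\mathcal L\phi\ge e^{B\chi}(c^2B^2-C'B)>C\phi$$
there. For small $\varepsilon$, the function $w-\varepsilon\phi$ is positive where $\mathcal K$ meets the boundary of the ball, and it vanishes at $z_0$. Its minimum contradicts (8).

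By Lemma 5 and continuity, $\nabla u$ is radial on the open set $\Omega\setminus M_0$. Suppose this set is nonempty. For each rotation field $A$, the function $Au$ vanishes on it. Moreover $Au\in W^{2,2}_{\rm loc}$ and $|\Delta_\psi(Au)|\le C|Au|$ almost everywhere. Unique continuation [Ar] gives $Au\equiv0$ in $\Omega$. Thus $\max(u,0)$ is rotationally invariant, as required.

### Case 2: $\mathcal Z=\emptyset$

We derive a contradiction. Put $\rho=u(x)+u(y)$. We first prove that for some $\varepsilon>0$,
$$w\ge\varepsilon\,\tau\rho\quad\text{on }\mathcal K. \tag{9}$$
This estimate replaces both Hopf's lemma and Serrin's corner lemma.

Let $\eta(s)=s+Bs^2$ and $\phi=\eta(\tau)\eta(\rho)$. Lemma 2(a) gives
$$\hat\nabla\tau=2h(|p|)e+O(\tau),\qquad\hat\nabla\rho=2\big(\nabla u-(\partial_eu)e\big)(x)+O(\tau). \tag{10}$$
Hence $\langle\hat\nabla\tau,\hat\nabla\rho\rangle=O(\tau)$. The functions $\mathcal L\tau$ and $\mathcal L\rho$ are bounded, and $s\eta'(s)\le2\eta(s)$. Therefore, where $x\in\Omega$,
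$$\frac{\mathcal L\phi}\phi\ge\frac{2B|\hat\nabla\tau|^2-C_1\eta'(\tau)}{\eta(\tau)}+\frac{2B|\hat\nabla\rho|^2-C_1\eta'(\rho)}{\eta(\rho)}, \tag{11}$$
with $C_1$ independent of $B$. Fix $B$ so that
$$8B\min\{h(t),\ \min_{\partial\Omega}|\nabla u|\}^2>C_1.$$

If (9) fails, then $w-\varepsilon_m\phi$ has a negative minimum on $\bar{\mathcal K}$ for a sequence $\varepsilon_m\downarrow0$. The minimum points are off the diagonal. For large $m$ they have $x\in\Omega$, because $w=\rho$ when $x\in\partial\Omega$.

Pass to a convergent subsequence. Since $w\to0$ and $\mathcal Z=\emptyset$, at least one of $\tau,\rho$ tends to zero.

- If $\tau\to0$, the first fraction in (11) tends to $+\infty$, by (10).
- If $\rho\to0$, the second tends to $+\infty$, because (8) gives $\hat\nabla\rho=2\nabla u(x)+o(1)$.

Each fraction stays bounded if its denominator does not tend to zero. This contradicts $\mathcal L\phi\le C\phi$ and proves (9).

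Divide (9) by $\tau$ and use Lemma 2. We obtain
$$-\partial_eu(x)\ge2\varepsilon h(t)\,u(x)\qquad\text{if }x\in\Omega,\ |e|=1,\ \langle\nabla V,e\rangle\ge h(t). \tag{12}$$
When $|x|=t$ we have $e=\partial_r$, and (12) follows by continuity.

By the definition of $t$, there are pairs $(x_m,y_m)\to(x_0,y_0)$ with $x_m\in\Omega$, $w(x_m,y_m)<0$ and $Z(x_m,y_m)\to t$.

Suppose $|x_0|>|y_0|$. Then $(x_0,y_0)\in\mathcal K$ and $w=0$ there. Since $\mathcal Z=\emptyset$, both points lie on $\partial\Omega$. This is impossible under (ii). Under (i), follow the curve of Proposition 4(a) with $v=-\nu(x_0)$, where $\nu$ is the outer normal. Since $|\nabla u(x_0)|=|\nabla u(y_0)|$, along this curve $w\le o(s)$ and $\rho\ge cs$ for small $s>0$. This contradicts (9).

Thus $|x_0|=|y_0|$. Lemma 2(a) gives $x_0=y_0$ and a unit vector $e$ at $x_0$ with
$$\langle\nabla V,e\rangle=h(t),\qquad\partial_eu(x_0)\ge0.$$
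By (12), $x_0\in\partial\Omega$, and so $\langle e,\nu\rangle\le0$.

Transport $e$ in parallel along the inward normal geodesic $\gamma(s)$. By (2), $\langle\nabla V,e\rangle$ is nondecreasing along it. So (12) gives $-\partial_eu(\gamma(s))\ge cs$ for small $s>0$. It follows that $e$ is tangent to $\partial\Omega$ and $\nabla^2u(\nu,e)>0$ at $x_0$.

Under (i) this contradicts $\partial_e|\nabla u|^2=0$. Under (ii), tangency contradicts $\langle\nabla V,e\rangle>0$. ∎

## 5. Proof of Theorem B

Let $\Omega\Subset M$ be the domain bounded by $\Sigma$. Let $u$ be a smooth function that is positive in $\Omega$, negative outside $\bar\Omega$, and equal to the signed distance near $\Sigma$. Extend $\nu=-\nabla u$ and $\mathcal A=-\nabla^2u$ off $\Sigma$. Put
$$w(x,y)=u(y),\qquad t=\sup\{Z(x,y):x\in\Omega,\ y\notin\bar\Omega\}.$$

If $t=0$, Lemma 3(d) shows that $\bar\Omega$ is rotationally invariant, and we are done. Assume $t>0$. As in Section 4, $w\ge0$ on $\mathcal K=\mathcal O_t\cap\{x\in\bar\Omega\}$. The next lemma replaces (7) and (8).

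**Lemma 6.** *There are constants $c,C>0$ with the following property. Let $\phi$ be smooth, let $w-\phi$ have a local minimum on $\mathcal K$ at $(x,y)$, and suppose $\omega:=w+|\nabla\phi|\le c$ there. Then $x\in\Sigma$. Moreover, there are a short mirror pair ending at $(x,y)$ with $|p|\ge t$, an orthonormal basis $b_i$ of $T_x\Sigma$, and numbers $a_i\in[c,C]$, such that*
$$|\nu_1-\nu(x)|+|\nu_2-\nu(y)|\le C\omega,$$
$$\sum_ia_i\nabla^2\phi(\hat b_i,\hat b_i)+q_0+\tfrac12\sum_ia_iQ(b_i)\le C\omega. \tag{13}$$

*Proof.* Call the minimum point $z_0$, and write $u_-=\max(-u,0)$. Minimize the $C^2$ function
$$w-\phi+m\,u_-(x)^3+|z-z_0|^4,\qquad z=(x,y),$$
over the intersection of $\mathcal O_t$ with a small closed ball around $z_0$. As $m\to\infty$, the minimizers $z_m=(x_m,y_m)$ converge to $z_0$.

Put $\mu_m=3m\,u_-(x_m)^2$. Proposition 4 at $z_m$ gives
$$\lambda_m\nu_1=\mu_m\nu(x_m)-\nabla_x\phi+o(1),\qquad\lambda_m\nu_2=\nu(y_m)+\nabla_y\phi+o(1).$$
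If $c$ is small, then $y_m$ is near $\Sigma$, so $\lambda_m=1+O(\omega)+o(1)$. Hence $\mu_m>0$ for large $m$. This means $x_m\notin\bar\Omega$, so $x\in\Sigma$.

Pass to a subsequence along which the mirror pairs and multipliers converge. The limits satisfy $\lambda,\mu=1+O(\omega)$, and the estimate on the normals follows.

Apply the Hessian inequality of Proposition 4 to vectors orthogonal to $\nabla u(x_m)$, and pass to the limit. This gives
$$\mu\,\mathcal A_x(v,v)-\mathcal A_y(Tv,Tv)\ge\nabla^2\phi(\hat v,\hat v)+\lambda Q(v),\qquad v\in T_x\Sigma. \tag{14}$$

Let $y'\in\Sigma$ be the point nearest to $y$. Since $T\nu(x)=\nu(y)+O(\omega)$, there is an isometry $T_x\Sigma\to T_{y'}\Sigma$ within $O(\omega)$ of $T$. Let $\mathcal A'$ be the pullback of $\mathcal A_{y'}$ by it. The equation for $\Sigma$ gives
$$F(\mathcal A_x)-F(\mathcal A')=-q_0+O(\omega).$$
The left side equals $\sum_ia_i(\mathcal A_x-\mathcal A')(b_i,b_i)$. Here $a_i,b_i$ are the eigenvalues and eigenvectors of the average of $F'$ over the segment from $\mathcal A'$ to $\mathcal A_x$. By compactness, the $a_i$ lie between two positive constants. Now (14) gives (13). ∎

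Let $\mathcal Z=\mathcal K\cap\{w=0\}$.

### Case 1: $\mathcal Z\ne\emptyset$

Apply Lemma 6 with $\phi=0$. It shows that $\mathcal Z\subset\Sigma\times\Sigma$. At each point of $\mathcal Z$, it also shows that $\nu_1,\nu_2$ are the normals of $\Sigma$ and that $q_0=q_1=(n-2)q_2=0$. By Lemma 1, either both normals are radial or $x,y\in M_0$.

We check the second assumption of Lemma 5 for $S=\Sigma$. If it fails for $\chi$, extend $\chi$ constantly in the normal directions. As in Section 4, with $\phi=e^{B\chi}-1$, we obtain a nearby nonpositive local minimum of $w-\varepsilon\phi$. Lemma 6, applied to $\varepsilon\phi$, gives
$$\sum_ia_i\nabla^2\phi(\hat b_i,\hat b_i)\le C(\phi+|\nabla\phi|). \tag{15}$$
On the other hand,
$$\Big(\sum_id\chi(\hat b_i)^2\Big)^{1/2}\ge\big||\nabla_x\chi|-|\nabla_y\chi|\big|-O(\omega).$$
For small $\varepsilon$, inequality (15) therefore implies $c'B^2\le C'(1+B)$, with constants independent of $B$. This is false for large $B$.

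By Lemma 5, $\nu$ is radial on $\Sigma\setminus M_0$. Suppose this open set is nonempty. For each rotation field $A$, the function $\langle A,\nu\rangle$ vanishes on it. This function solves the linearized equation, which is elliptic with smooth coefficients. By [Ar] it vanishes identically, so $\Sigma$ is a centred sphere.

### Case 2: $\mathcal Z=\emptyset$

We claim that $w\ge\varepsilon\tau$ on $\mathcal K$ for some $\varepsilon>0$. If not, take $\phi=\tau+B\tau^2$ and consider negative minima of $w-\varepsilon_m\phi$ on $\bar{\mathcal K}$, with $\varepsilon_m\downarrow0$.

These minima are off the diagonal, and $\tau\to0$ because $\mathcal Z=\emptyset$. At them $u(x)=0$ by Lemma 6, and $u(y)=o(\tau)$. Lemma 2(a) then gives $\langle e,\nu(x)\rangle\to0$. By the first formula in (10),
$$\sum_id\tau(\hat b_i)^2\ge4h(t)^2-o(1).$$
In the limit, (15) gives $8cBh(t)^2\le C'$, with $C'$ independent of $B$. Choosing $B$ large proves the claim.

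By the claim and Lemma 2,
$$\langle\nu,e\rangle\ge\varepsilon h(t)\qquad\text{if }x\in\Sigma,\ |x|>t,\ |e|=1,\ \langle\nabla V,e\rangle\ge h(t). \tag{16}$$

Choose convergent pairs with $x_m\in\Omega$, $y_m\notin\bar\Omega$ and $Z(x_m,y_m)\to t$. Since $\mathcal Z=\emptyset$, their limit is a diagonal point $(x_0,x_0)$ with $x_0\in\Sigma$. Lemma 2(a) gives a unit vector $e$ at $x_0$ with $\langle\nabla V,e\rangle=h(t)$ and $\langle\nu,e\rangle\le0$.

By (16), $|x_0|=t$, and hence $e=\partial_r$. By (16) and continuity, $r\le t$ on $\Sigma$ near $x_0$. Thus $\nu(x_0)=-\partial_r$. A radial mirror pair of small length based at $x_0$ then ends at a point of $\mathcal O_t$ with $x\in\Omega$ and $y\notin\bar\Omega$. This contradicts $w\ge0$. ∎

## 6. Proof of Theorem C

Write $P$ and $|\cdot|_\psi$ for weighted perimeter and volume. First suppose that $M_0$ has empty interior and that $E\Subset M$ is a minimizer of positive volume. We show that $E$ is a centred ball.

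As in [Ch], we symmetrize. Replace each set $E\cap\partial B_r$ by a spherical cap of equal area about a fixed axis. This does not increase $P$ [MHH], so the resulting set $E^*$ is also a minimizer.

By regularity theory [Mo], $\partial E^*$ is smooth outside a closed set of dimension at most $n-8$. Its tangent cones are area-minimizing, and it is smooth wherever a tangent cone is a hyperplane. The singular set is $O(n-1)$-invariant, so it lies on the axis. There the link of a tangent cone consists of minimal parallels of $S^{n-1}$, so it is the equator. Hence $\partial E^*$ is smooth.

The weighted mean curvature has the same constant value on all components of $\partial E^*$. By Theorem B, each component is a centred sphere, since connected subsets of $M_0$ now lie in centred spheres. Outer boundary spheres have positive weighted mean curvature and inner ones have negative weighted mean curvature. So $E^*$ is a centred ball, and therefore so is $E$.

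It remains to prove the inequality for a set contained in some $B_R\Subset M$. We modify the data outside $B_R$ so that $R_0=\infty$ and (H) still holds. To do so, let $K$ decrease to a fixed negative constant over a sufficiently short interval after $R$, which keeps $h'>0$, and cut off $\psi''$ there. Then add $\varepsilon r^2$ to $\psi$. Now $M_0=\{o\}$ and $\psi'\to\infty$.

Apply the divergence theorem to $e^\psi\partial_r$ on $E\setminus B_s$, where $E$ has finite volume and perimeter. For almost every $s$ this gives
$$P(E\cap B_s)\le P(E)-\psi'(s)\,|E\setminus B_s|_\psi. \tag{17}$$
So minimizing sequences lose no volume at infinity, and minimizers exist.

They are bounded. Indeed, a small loss of volume can be restored inside a fixed ball at a proportional cost in perimeter. Then (17) forces $|E\setminus B_s|_\psi=0$ for large $s$.

By the first part of the proof, the minimizers are centred balls. Letting $\varepsilon\to0$ proves the inequality. ∎

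## 7. Proof of Proposition D

Here $g$ is Euclidean and $\psi=\alpha\log r$. Put $d=n+\alpha$. If $Y_m$ is a spherical harmonic of degree $m$, then $r^{\beta_m}Y_m$ is $\Delta_\psi$-harmonic, where $\beta_m\ge0$ solves
$$\beta_m(\beta_m+d-2)=m(m+n-2).$$

Fix a large $s$. For small $v\in H^s(S^{n-1})$, let $\Omega_v=\{r<1+v\}$, and write its torsion function as
$$u=\frac{1-r^2}{2d}+z.$$
The function $z$ is determined by $\Delta_\psi z=0$ in $\Omega_v\setminus\bar B_{1/2}$, with
$$z=\frac{(1+v)^2-1}{2d}\ \text{ on }\partial\Omega_v,\qquad\partial_rz=\Lambda_\alpha z\ \text{ on }\partial B_{1/2}.$$
Here $\Lambda_\alpha Y_m=2\beta_mY_m$. The last condition says that $z$ extends to a bounded weak solution in $B_{1/2}$.

Pull this problem back to a fixed shell, by a diffeomorphism that depends affinely on $v$ and is the identity near $\partial B_{1/2}$. The resulting linear problem for $z\in H^{s+1/2}$ depends smoothly on $(\alpha,v)$. At $v=0$ it is elliptic and coercive, since $\Lambda_\alpha\ge0$, and hence invertible.

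Let $G(\alpha,v)\in H^{s-1}(S^{n-1})$ be the boundary value of $|\nabla u|$ minus its mean. Then $G$ is smooth and $G(\alpha,0)=0$. To first order, $v=\varepsilon Y_m$ gives $z=\varepsilon r^{\beta_m}Y_m/d$. Therefore
$$D_vG(\alpha,0)Y_m=\frac{1-\beta_m}{d}\,Y_m,\qquad m\ge1.$$

Restrict $G$ to axially symmetric functions of mean zero. At $\alpha=n+1$ we have $\beta_2=1$, and $\beta_m\neq1$ for $m\ne2$. Since $\beta_m\sim m$, the linearization is Fredholm of index zero, with kernel spanned by the zonal harmonic $Y_2$. Also $\partial_\alpha\beta_2<0$, which is the transversality condition.

The Crandall–Rabinowitz theorem [CR] gives zeros of $G$ with $v=\varepsilon Y_2+o(\varepsilon)$ and $\alpha\to n+1$. For small $\varepsilon\ne0$, these domains are convex and are not balls. ∎
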